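\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2cm]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\PGL}{{\rm PGL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Fr}{{\rm Fr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\A}{\mathbb A}
\newcommand{\FF}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\oo}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
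\newcommand{\cY}{\mathcal Y}
\newcommand{\fY}{\mathfrak Y}

\begin{document}
\title[The Riemann Hypothesis for Complexes Arising from $\PGL(n)$]{The Riemann Hypothesis for Zeta Functions of Complexes Arising from $\PGL(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kang and Li gave a closed form for the zeta function of a finite quotient $X_\G$ of the building of $\PGL_3(F)$, for which the Riemann hypothesis is equivalent to $X_\G$ being Ramanujan. We prove that when $F$ has positive characteristic the Riemann hypothesis holds for every $\G$. The same is true for $\PGL_n(F)$ when $n$ is an odd prime, and for no other $n$. For composite $n$ we also construct Ramanujan complexes which are not strongly Ramanujan. For lattices of unitary type we use the recent proof of the Margulis--Platonov conjecture over function fields.
\end{abstract}
\maketitle

\section{Introduction}

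\subsection{} The zeta function of a finite connected $(q+1)$-regular graph $X$ goes back to Ihara \cite{Ih1}. It is an Euler product over primitive closed geodesics, and it equals
$$\frac{(1-u^2)^{\chi(X)}}{\det(I-Au+qu^2I)},$$
where $A$ is the adjacency matrix. The analogy with curves over finite fields stops at the Riemann hypothesis. This holds for Ramanujan graphs, but fails, for example, for long cyclic covers of any given $X$.

\subsection{} Let $F$ be a nonarchimedean local field with residue field $\FF_q$. In this introduction $\G$ is a discrete, cocompact, torsion-free subgroup of $\PGL_n(F)$ which preserves the types of vertices, and $X_\G$ is the quotient of the Bruhat--Tits building by $\G$. For $n=3$, Kang and Li defined $Z(X_\G,u)$ by counting closed geodesics made of edges. Write $A_1,A_2$ for the Hecke operators on vertices, and $L_E$, $L_B$ for their adjacency operators on edges and on pointed chambers.

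\begin{theorem}[Kang--Li \cite{KL}, Kang--Li--Wang \cite{KLW}]\label{KL}
For $n=3$,
$$Z(X_\G,u)=\frac{1}{\det(I-L_Eu)\det(I-L_Eu^2)}=\frac{(1-u^3)^{\chi(X_\G)}}{\det(I-A_1u+qA_2u^2-q^3u^3I)\det(I+L_Bu)}.$$
Each of the following conditions on absolute values is equivalent to $X_\G$ being Ramanujan:
\begin{enumerate}
\item it is $q^{-1}$ for every nontrivial zero of $\det(I-A_1u+qA_2u^2-q^3u^3I)$;
\item it is $q^{-1}$ or $q^{-1/2}$ for every nontrivial zero of $\det(I-L_Eu)$;
\item it is $1$, $q^{-1/4}$ or $q^{-1/2}$ for every nontrivial zero of $\det(I+L_Bu)$.
\end{enumerate}
\end{theorem}

Kang and Yu \cite{KY} recently extended the identity to all $n$. Put
$$P_\G(u)=\det\Big(\sum_{i=0}^n(-1)^iq^{i(i-1)/2}A_iu^i\Big),\qquad A_0=A_n=I.$$
They express $(1-u^n)^{\chi(X_\G)}/P_\G(u)$ as an alternating product of geodesic zeta functions of dimensions $1,\dots,n-1$. The one-dimensional representations of $\PGL_n(F)$ contribute the trivial factor $\prod_{j=0}^{n-1}(1-q^{jn}u^n)$ of $P_\G$. We say that $X_\G$ satisfies the {\it Riemann hypothesis} if the other zeros lie on $|u|=q^{-(n-1)/2}$. Equivalently, $X_\G$ is Ramanujan: each spherical constituent of $L^2(\G\backslash\PGL_n(F))$ is tempered or one-dimensional.

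\subsection{} These results do not say which $X_\G$ satisfy the Riemann hypothesis. In positive characteristic it was proved in \cite{Li,LSV,Sa} for suitable congruence subgroups of division algebras, and in \cite{LSV} for all congruence subgroups of division algebras of prime degree. Our first result removes every hypothesis on $\G$.
\smallskip

{\bf Theorem A.} {\it Suppose $F$ has positive characteristic and $n=3$. For every $\G$,
$$Z(X_\G,u)=\frac{(1-u^3)^{\chi(X_\G)-1}}{(1-q^3u^3)(1-q^6u^3)\,P(u)\,\det(I+L_Bu)},$$
where $P\in\Z[u]$ has all its zeros on $|u|=q^{-1}$. Thus the three conditions of Theorem \ref{KL} always hold, and every $X_\G$ is a Ramanujan complex.}
\smallskip

This is false in characteristic zero, where there are non-Ramanujan quotients \cite{EFMP}. In positive characteristic we find the exact range of the statement.
\smallskip

{\bf Theorem B.} {\it Suppose $F$ has positive characteristic and $n\ge2$. The Riemann hypothesis holds for all $X_\G$ if and only if $n$ is an odd prime.}
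\smallskip

Following Kang \cite{Ka} (see also \cite{Fi}), call $X_\G$ {\it strongly Ramanujan} if each Iwahori-spherical constituent of $L^2(\G\backslash\PGL_n(F))$ is tempered or one-dimensional. The passage from vertices to edges and chambers in Theorem \ref{KL} works because, for $n=3$, Ramanujan complexes are strongly Ramanujan. This too fails for composite $n$. We know of no earlier example.
\smallskip

{\bf Theorem C.} {\it Suppose $F$ has positive characteristic, $n$ is composite, and $q$ is neither a prime nor $8$. Then there is an infinite tower of complexes $X_\G$ which are Ramanujan but not strongly Ramanujan.}
\smallskip

For primes $n\ge5$ we do not prove that every $X_\G$ is strongly Ramanujan.

\subsection{} We outline the proof of Theorem B for $n$ an odd prime. The group $\G$ is arithmetic, and comes from a division algebra or from the unitary group of one. For congruence subgroups we compare the weights of a Galois representation at two places (\S7). This use of purity follows \cite{GHS}; see \cite{DMZ} for the analogous result over number fields, and compare \cite{RG} for graphs.

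The main difficulty is that $\G$ need not visibly contain a congruence subgroup. Serre's conjecture predicts that it does, but the literature leaves the anisotropic groups of type $A$ open (see \cite{PR1,Ra}), so we prove what we need in \S\S2--6. We use a family $Y$ of shtukas over a curve. Its fibre at a split place $v$ contains a subvariety $Z_v$ whose finite covers correspond to the finite index subgroups of a $\{v\}$-arithmetic group (\S4). A Lefschetz theorem extends covers from $Z_v$ to the family (\S5), and this lets us move them from one place to the others (\S6).

The link between such covers and arithmetic groups is an idea of Ihara \cite{Ih2}. The shape of $Z_v$ is a case of the results of G\"ortz and He \cite{GH}. Since $Y$ need not be proper \cite{Lau}, the Lefschetz theorems of \cite{SGA2} do not apply, and we count formal sections in the manner of Hartshorne \cite{Ht}.

Three of our inputs are cited as preprints: \cite{FS,LH} in \S7, and the proof \cite{OA} of the Margulis--Platonov conjecture in \S2.2. The last is needed only for unitary lattices which are not assumed to contain a congruence subgroup.

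\section{Cocompact lattices}

\subsection{The arithmetic structure of $\G$}
Until the end of \S7.1, $F$ has characteristic $p>0$ and $n$ is an odd prime. By the arithmeticity theorem \cite[Ch.~IX]{Ma}, \cite{Ve}, there are a global field $k$, a place $v_0$ with $k_{v_0}=F$, and an anisotropic $k$-form $G$ of $\SL_n$, split at $v_0$, such that $\G$ is commensurable with the image of a $\{v_0\}$-arithmetic subgroup of $G(k)$.

By the Hasse principle \cite{Ha}, an anisotropic hermitian form of the second kind over $k$ has rank at most $2$. As $n$ is odd, $G$ is therefore $\SL_1(D)$ or ${\rm SU}_1(D)$, for a division algebra $D$ of degree $n$ with center $k'$. In the first case $k'=k$; in the second $k'/k$ is separable quadratic. The algebra $D$ ramifies only over places which split in $k'$. Since $n$ is prime, we can fix a place $w$ with $G(k_w)=\SL_1(D_w)$ for a division algebra $D_w$ over $k_w$.

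Let $C$ be the smooth projective curve of $k$, over its constant field $\FF$. Fix an $\oo_C$-order $\cD$ in $D$ and a smooth affine model $\cG$ of $G$ with connected fibres, acting on $\cD$ by left multiplication. We choose them together with a finite subscheme $N\subset C\smallsetminus\{v_0\}$ so that, over $C^\circ=C\smallsetminus N$, the order $\cD$ is Azumaya with \'etale center and $\cG$ is a closed reductive subgroup of $\GL(\cD)$. Then $w\in N$.

Let $K=\prod K_v\subset G(\A)$ be the principal congruence subgroup of level $N$. Let $S$ be the set of places of $C^\circ$ which split in $k'$, so that $v_0\in S$. For $\Sigma\subset S$ put
$$\G_\Sigma=\{\g\in G(k):\g\in K_v\text{ for all }v\notin\Sigma\},\qquad \G_v=\G_{\{v\}}.$$
These groups are torsion-free, because $K_w$ is pro-$p$ and $D^\times$ has no element of order $p$.

\subsection{Congruence subgroups}
\begin{theorem}\label{csp}
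Every subgroup of finite index in $\G_{v_0}$ contains a congruence subgroup.
\end{theorem}

The statement does not depend on $N$, which we may enlarge. We shall prove the following.

\begin{proposition}\label{extend}
Let $N$ be large and let $\G'$ be normal of finite index in $\G_{v_0}$. There are a cofinite subset $S'\subset S$ containing $v_0$ and a homomorphism from $\G_{S'}$ to a finite group whose kernel meets $\G_{v_0}$ in $\G'$.
\end{proposition}

To deduce the theorem, recall the Margulis--Platonov property: every noncentral normal subgroup of $G(k)$ is the preimage of an open subgroup of the product of the compact groups among the $G(k_v)$. For $\SL_1(D)$ it is due to Potapchik--Rapinchuk, Segev and Segev--Seitz (see \cite[\S3.5]{PR1}). For all groups over function fields it is proved in \cite{OA}. Granting it, Prasad and Rapinchuk \cite{PR2} show that the $S'$-congruence kernel is trivial whenever $S'$ contains no anisotropic place and contains almost all places split in $k'$. So the kernel in Proposition \ref{extend} contains a congruence subgroup of $\G_{S'}$, and Theorem \ref{csp} follows.

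\section{A family of shtukas}

\subsection{The moduli problem}
For an $\FF$-scheme $T$, let $\Fr$ be the endomorphism of $C\times T$ given by the Frobenius of $T$ over $\FF$. Let $Y(T)$ classify a point $x\in C^\circ(T)$, called the leg, a $\cG$-torsor $\cE$ on $C\times T$ trivialized along $N$, and an isomorphism $\varphi:\Fr^*\cE\to\cE$ away from $x$. We require that $\varphi$ respect the trivializations and have relative position at most $\theta=(1,0,\dots,0,-1)$ at $x$.

We use these standard facts \cite{Va}, \cite[\S\S2, 12]{VL}, \cite{AH}. The stack $Y$ is separated, Deligne--Mumford and locally of finite type. \'Etale locally it is the product of $C^\circ$ with the Schubert variety of $\theta$. Hence $Y\to C^\circ$ is flat, with normal Cohen--Macaulay fibres of dimension
$$d=2n-2,$$
and it is smooth where $\varphi$ has a pole. The remaining points, the {\it trivial shtukas}, form sections $y_g:C^\circ\to Y$ indexed by $g\in G(k)\backslash G(\A)/K$.

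\subsection{Quasi-projectivity}
Put $V=\cE\times^{\cG}\cD$. This is a vector bundle of fixed degree with a right action of $\cD$.

\begin{lemma}\label{qp}
Let $E$ be a large multiple of $v_0$, and put $W=H^0(C,V(E))$. If $N$ is large, then $Y$ is a quasi-projective scheme and $(\det W)^{-1}$ is ample.
\end{lemma}
\begin{proof}
Take a geometric point of $Y$. On $V$ the maps $\varphi^{\pm1}$ have at most a simple pole. So if the Harder--Narasimhan slopes of $V$ jump by more than a constant depending only on $\cD$, the corresponding subbundle $V'$ is stable under $\cD$, and under $\varphi$ away from $x$. It has constant rank over the center of $\cD$, because Frobenius permutes the geometric components of the curve of $k'$ transitively. Taking $\varphi$-invariants in the completions at $w$, we get a nonzero proper right ideal of $D\otimes_kk_w$ which is free over $k'\otimes_kk_w$. There is none, since $D\otimes_k k_w$ is a product of division algebras. Thus $V$, and with it $\cE$, ranges over a bounded family independent of $N$. In particular $Y$ is of finite type.

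Choose $E$ so that $V(E)$ has no $H^1$ and is generated by $W$. Choose another multiple $E'$ of $v_0$ so that the kernel of $W\otimes\oo_C\to V(E)$ is globally generated after twisting by $E'$. Enlarge $N$ so that
$$H^0(V(E+E'-N))=0,\qquad {\rm Hom}(\Fr^*V,V(x-N))=0.$$
The level structure embeds $W$ in $H^0(\cD|_N)$, so $Y$ maps to the product of $C^\circ$ and a Grassmannian. The subspace $W$ determines $V$ with its level structure, since the relations form the kernel of $W\otimes H^0(\oo(E'))\to H^0(\cD|_N)$. It then determines the action of $\varphi$ on $V$, and shows that there are no automorphisms.

This map is unramified. Indeed, in a first order deformation $\Fr^*\cE$ is constant, hence so is $\cE$ away from the leg. If $x$, $V$ and $\varphi$ are constant, then $\cE$ is also constant along the leg. The map is therefore representable, separated and quasi-finite, hence quasi-affine.
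\end{proof}

Fix such an $N$. Let $Y^\circ\subset Y$ be the union of the connected components of the fibres which meet $y_1$. It is open (EGA IV, 15.6.5), and its fibres are geometrically integral.

\subsection{The family near a split place}\label{local}
In the rest of this section and in \S\S4--5 fix $v\in S$, with uniformizer $z$ and residue field $\FF_Q$. Let $\ka=\overline\FF$ and $R=\ka[[t]]$. Fix a dominant map $\Spec R\to C^\circ$ sending the closed point to $v$, and let $\zeta\in R$ be the image of $z$. Write $Y_v$ for the special fibre of $Y_R$, and put $\cY=Y^\circ_R$. The scheme $\cY$ is integral and normal, and it is regular away from the sections $y_g$.

Choose an affine \'etale neighborhood $C_1$ of $v$, defined over $\FF_Q$, on which $\cG\cong\SL_n$. Then $\cE$ gives a vector bundle $L$ of rank $n$, with trivial determinant, on $C_1\times_{\FF_Q}Y_R$. The iterate $\Phi=\varphi^{\deg v}$ acts on it semilinearly for $\sigma=\Fr^{\deg v}$. We work near the leg $z=\zeta$ and its translates $z=\zeta^{Q^i}$, and write $\Phi^jL$ for the lattice spanned by the image of $L$. Define
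$$\la=\det\big((z-\zeta)^{-1}L/\Phi L\big).$$
Near the leg, $V$ is a sum of $n[k':k]$ copies of $L$ or its dual. Comparing the determinants of cohomology of $V(E)$ and $\Fr^*V(E)$ gives $(\det W)^{1-|\FF|}\cong\la^{n[k':k]}$. So $\la$ is ample.

\section{The basic locus}

Let $Z=Z_v\subset Y_v$ be the set of points at which all Newton slopes of $\Phi$ are zero.

\subsection{Hasse invariants}
For $a,b\ge1$ let $Y^{a,b}\subset Y_v$ be the closed set where
$$z\Phi^jL\subset L\qquad\text{for }-b\le j\le a.$$
Thus $Y^{1,1}=Y_v$. Let $\tilde Y^{a,b}$ be the reduced scheme which parametrizes, over $Y^{a,b}$, the lattices $L'$ containing both $L$ and $\Phi L$ with colength one. It is proper and surjective over $Y^{a,b}$, and $L'=L+\Phi L$ except at the trivial shtukas. With $\ell_1=L'/L$ and $\ell_2=L'/\Phi L$ we have $\la=\ell_1^{-1}\otimes\ell_2$.

On $\tilde Y^{a,b}$ the map $z\Phi^a$ preserves $L$ and $L'$, and $z\Phi^{-b}$ preserves $\Phi L$ and $L'$. They induce linear maps $\sigma^{a*}\ell_1\to\ell_1$ and $\ell_2\to\sigma^{b*}\ell_2$, that is, sections
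$$h_a\in H^0(\ell_1^{1-Q^a}),\qquad h'_b\in H^0(\ell_2^{Q^b-1}).$$
These vanish exactly over $Y^{a+1,b}$ and $Y^{a,b+1}$, respectively.

\begin{lemma}\label{hasse}
We have $Z\subset Y^{a,b}$ for all $a,b$, with equality if $a+b>n$. There are closed subschemes $Y_v=Y^0\supset Y^1\supset\dots\supset Y^{n-1}$ such that $Y^c$ has support $\bigcup_{a+b=c+2}Y^{a,b}$ and is the zero scheme of a section $s_c\in H^0(Y^{c-1},\la^{e_c})$, with $e_c>0$. For $a+b=c+1$ we have, on $\tilde Y^{a,b}$,
\begin{equation}\label{sc}
s_c=h_a^{\,e_c/(Q^a-1)}\,(h_b')^{\,e_c/(Q^b-1)}.
\end{equation}
\end{lemma}
\begin{proof}
If $h_a\ne0$ at a point, then $z\Phi^a$ is not topologically nilpotent on $L'$, so $-1/a$ is a slope. Likewise $h_b'\neq0$ gives the slope $1/b$. By induction $Z\subset Y^{a,b}$.

On $Y^{a,b}$ the slopes lie in $[-1/a,1/b]$ and have sum zero. The positive slopes have an integral sum. So a point outside $Z$ has at least $a$ negative and $b$ positive slopes, and $a+b\le n$.

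Suppose $Y^{c-1}$ is defined. For $e_c$ sufficiently divisible, (\ref{sc}) defines a section on $\coprod_{a+b=c+1}\tilde Y^{a,b}$. It vanishes exactly over $\bigcup_{a+b=c+2}Y^{a,b}$. Outside this set every geometric point of $Y^{c-1}$ has just one preimage. Sections of line bundles on perfect schemes descend along proper surjections \cite[Theorem 4.1]{BS}, so ours descends to the perfection of $Y^{c-1}$. After multiplying $e_c$ by a power of $p$, it is defined on $Y^{c-1}$.
\end{proof}

\subsection{Covers of the basic locus}
The volume of a lattice in $\ka((z))^n$ is its index relative to $\ka[[z]]^n$, larger lattices having larger volume. Let $M=M_v$ be the reduced scheme of lattices $L$ of volume $0$ such that $(L+\sigma L)/L$ has length at most one. Modifying $y_g$ at $v$ gives a map
\begin{equation}\label{unif}
M\times G(\A^v)/K^v\longrightarrow Z
\end{equation}
which is invariant under $G(k)$. Over perfect schemes, $M\times\{1\}$ classifies points of $Y_v$ together with an isomorphism to $y_1$ over $C\smallsetminus\{v\}$.

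\begin{proposition}\label{basic}
The set $Z$ is projective and connected, has dimension $n-1$, and contains all trivial shtukas. After perfection $M\to Z$ is a $\G_v$-torsor. The scheme $M$ is connected and its finite \'etale covers are trivial. Hence finite \'etale covers of $Z$ correspond to finite $\G_v$-sets.
\end{proposition}
\begin{proof}
View a facet $\mathfrak f$ of the building of $\SL_n(k_v)$ as a periodic chain of $\sigma$-stable lattices. Let $\Lambda^-$ be its largest member of volume $\le0$ and $\Lambda^+$ its smallest member of volume $\ge0$. Put
$$M(\mathfrak f)=\{L\in M:\Lambda^-\subset L\subset\Lambda^+\}.$$
This set shrinks as $\mathfrak f$ grows. For $L\in M$, Lemma \ref{hasse} gives $z\sigma^jL\subset L$ for all $j$. So $\bigcap_j\sigma^jL$ and $\sum_j\sigma^jL$ span a facet $\mathfrak f(L)$ with $L\in M(\mathfrak f(L))$. If $L\in M(\mathfrak f)$, then $\mathfrak f\cup\mathfrak f(L)$ is a facet and $L\in M(\mathfrak f\cup\mathfrak f(L))$. Thus the $M(\mathfrak f)$ form a locally finite closed cover of $M$.

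If $M(\mathfrak f)$ is not a point, it is the variety of $i$-dimensional subspaces $U\subset\ka^m$ with $\dim(U+\sigma U)\le i+1$, where $0<i<m\le n$. By the Lang map it has the local structure of a Schubert variety, so it is normal of pure dimension $m-1$. Consider the rational map
$$\mathbb P^{m-1}\dashrightarrow M(\mathfrak f),\qquad u\mapsto\langle u,\sigma u,\dots,\sigma^{i-1}u\rangle.$$
Repeating the operation $U\mapsto U\cap\sigma^{-1}U$ shows that each $U$ without a rational line has exactly one preimage. The other $U$ lie in finitely many varieties of the same kind in $\ka^{m-1}$. So the map is dominant and generically radicial. It is defined outside codimension two, hence on a simply connected variety. Therefore $M(\mathfrak f)$ is irreducible and simply connected.

It follows that $M$ is connected. Given a finite \'etale cover of $M$, its sets of sections over the $M(\mathfrak f)$ form a local system on the poset of facets. This system is constant because the building is contractible. By the remark on $\mathfrak f\cup\mathfrak f(L)$, the resulting sheets agree over each point $L$. So the cover is trivial.

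At a geometric point of $Z$ there is a $\Phi$-stable lattice of volume $0$. Modifying the shtuka accordingly gives a trivial shtuka. By strong approximation $G(\A^v)=G(k)K^v$, so this trivial shtuka is isomorphic to $y_1$ over $C\smallsetminus\{v\}$. The automorphism group of $y_1$ there is $\G_v$. Hence $\G_v\backslash M\to Z$ is bijective on geometric points. Since $\G_v$ acts freely and cocompactly on the building, it acts freely on $M$ with proper quotient. The map is thus a universal homeomorphism, and the remaining claims follow.
\end{proof}

In particular $Z\subset\cY$. Since $Y_v$ is Cohen--Macaulay and $Z$ has codimension $n-1$, the $s_c$ form a regular sequence near $Z$. There $Y^c$ is Cohen--Macaulay of pure dimension $d-c$.

\section{Extending covers of the basic locus}

Let $\fY$ be the formal completion of $\cY$ along $Z$. It is connected and, by excellence, normal. Put
$$\mu=\frac{\deg_\la Y^{n-1}}{e_1\cdots e_{n-1}}.$$
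We show that $\mu$ governs the growth of both formal and algebraic sections of $\la^m$.

\subsection{Counting formal sections}
\begin{proposition}\label{formal}
For a vector bundle $\cF$ on $\fY$, the $R$-module $H^0(\fY,\cF\otimes\la^m)$ is free of rank $\rk(\cF)\,\mu\, m^d/d!+O(m^{d-1})$.
\end{proposition}
\begin{proof}
Let $\fY^c$ be the completion of $Y^c$ along $Z$, and put $h^i_c(m)=\dim H^i(\fY^c,\cF\otimes\la^m)$ for $i=0,1$. We prove by descending induction on $c$ that these numbers are finite, vanish for $m\ll0$, and satisfy
$$h^1_c(m)=O(m^{d-c-2}),\qquad h^0_c(m)=\rk(\cF)\,\mu\, e_1\cdots e_c\,\frac{m^{d-c}}{(d-c)!}+O(m^{d-c-1})$$
as $m\to\infty$. For $c=n-1$ this follows from Serre vanishing and duality, because $Y^{n-1}$ is projective and Cohen--Macaulay of dimension $n-1\ge2$.

The sheaf $\cF\otimes\la^m$ on $\fY^{c-1}$ is the limit of its quotients by powers of $s_c$. These are filtered by the sheaves $\cF\otimes\la^{m-je_c}$ on $\fY^c$. Their $H^0$ and $H^1$ are finite-dimensional, so the Mittag-Leffler condition holds, and
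$$h^i_{c-1}(m)\le\sum_{j\ge0}h^i_c(m-je_c).$$
This gives finiteness, vanishing and the bound on $h^1_{c-1}$. The exact sequence of $s_c$ gives
$$h^0_{c-1}(m)-h^0_{c-1}(m-e_c)=h^0_c(m)+O\big(h^1_{c-1}(m-e_c)\big),$$
and summing completes the induction.

In the same way $H^i=H^i(\fY,\cF\otimes\la^m)$ is $t$-adically complete for $i=0,1$, and $\dim H^i/tH^i\le h_0^i(m)$. So both modules are finitely generated. The module $H^0$ is torsion-free of rank $h^0_0(m)-\dim H^1[t]$, and $\dim H^1[t]\le h^1_0(m)$.
\end{proof}

\subsection{Counting algebraic sections}
\begin{proposition}\label{algebraic}
We have $\rk_RH^0(\cY,\la^m)\sim\mu\, m^d/d!$.
\end{proposition}
\begin{proof}
Restriction to $\fY$ is injective, so only the lower bound needs proof.

{\it Step 1: linear systems.} For $r\ge1$ put $\Pi_r=\prod_{i<r}(z-\zeta^{Q^i})$ and $[r]=1+Q+\dots+Q^{r-1}$. Then $\Pi_rL\subset\Phi^rL\subset\Pi_r^{-1}L$. The quotient $\Pi_r^{-1}L/\Phi^rL$ is a vector bundle on $\cY$ of rank $nr$ and determinant $\la^{[r]}$.

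Fix sections $\varepsilon_1,\dots,\varepsilon_l$ generating some $L\otimes\la^\alpha$ on $C_1\times\cY$. Fix also a finite system $H$ of sections of a power of $\la$ which embeds $\cY$ in a projective space over $R$. The elements $z^j\Pi_r^{-1}\varepsilon_i$ with $0\le j<2r$ generate $(\Pi_r^{-1}L/\Phi^rL)\otimes\la^\alpha$. Let $\Theta_r$ consist of their $nr$-fold wedge products, each multiplied in all ways by $r^3$ elements of $H$. Then $\Theta_r$ embeds $\cY$, and consists of sections of $\la^{m_r}$ with
$$m_r=[r]+O(r^3).$$

Choose an affine open $U$ in the special fibre of $\cY$ which contains the generic points of $Z$. After a general linear change of the $\varepsilon_i$ and shrinking $U$, we may assume that on $U$ the $s_c$ form a regular sequence, $\la$ is trivial, and $\varepsilon_1,\dots,\varepsilon_n$ is a basis of $L$ along $z=0$.

{\it Step 2: an inequality on curves.} Take an integral curve in $Y^{c-1}\cap U$ which is not contained in $Y^c$, and let $B$ be its smooth projective model. Write $\nu(s)$ for the number of zeros of a section $s$ on the part of $B$ over $U$. Write $\deg_HB$ and $\deg_{\Theta_r}B$ for the degrees of the two maps from $B$ to projective space. We claim that for $r$ large, independently of $B$,
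\begin{equation}\label{curve}
[r]\,\nu(s_c)/e_c\le\deg_{\Theta_r}B.
\end{equation}

In the basis $\varepsilon_1,\dots,\varepsilon_n$, the entries of $z^j\Phi^{\pm j}$ for $j\le n$ are regular near $\{z=0\}\times U$. So they are quotients $f/g$ of functions on $C_1\times U$ with $g=1$ at $z=0$. The coefficient of $z^i$ in such an entry is a polynomial of degree $O(i+1)$ in finitely many fixed functions on $U$. Each of these functions has degree $O(\deg_HB)$ on $B$. Hence there is an effective divisor $\Delta$ on $B$, of degree $O(\deg_HB)$, such that the poles of this coefficient are bounded by $(i+1)\Delta$.

Put $\beta=r+n$. For $0\le i\le r$, the lattice $\Phi^iL$ over $\ka(B)$ defines a subspace of $z^{-\beta}L/z^\beta L=\ka(B)^{2n\beta}$. Let $L_i\subset\oo_B^{2n\beta}$ be the subbundle with this generic fibre. For $i<r$ define $L_i'$ in the same way from $\Phi^iL+\Phi^{i+1}L$. Over $U$ the line bundles $L_i'/L_i$ and $L_i'/L_{i+1}$ are $\sigma^{i*}\ell_1$ and $\sigma^{i*}\ell_2$.

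Our curve lies in some $Y^{a,b}$ with $a+b=c+1$. The operators $z\Phi^a$ and $z\Phi^{-b}$ induce rational maps
$$\sigma^{a*}(L_i'/L_i)\dashrightarrow L_i'/L_i,\qquad L_i'/L_{i+1}\dashrightarrow\sigma^{b*}(L'_i/L_{i+1}).$$
Over $U$ they are the $Q^i$-th powers of $h_a$ and $h_b'$, since they commute with $\Phi^i$. They involve only the first $O(r)$ coefficients of the matrices above, so their poles are bounded by $O(r)\Delta$. Counting zeros gives
\begin{align*}
Q^i\nu(h_a)&\le(1-Q^a)\deg(L_i'/L_i)+O(r)\deg_HB,\\
Q^i\nu(h'_b)&\le(Q^b-1)\deg(L_i'/L_{i+1})+O(r)\deg_HB.
\end{align*}
By (\ref{sc}), $Q^i\nu(s_c)/e_c\le\deg L_i-\deg L_{i+1}+O(r)\deg_HB$. Summing over $i<r$, we get
$$[r]\,\nu(s_c)/e_c\le-\deg L_r+O(r^2)\deg_HB.$$
The wedge products in Step 1 which use only $\varepsilon_1,\dots,\varepsilon_n$ are the Pl\"ucker coordinates of $\Phi^rL$. Hence $\deg_{\Theta_r}B\ge-\deg L_r+r^3\deg_HB$. This proves (\ref{curve}).

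{\it Step 3: degrees.} Let $\delta_c$ be the degree, with multiplicities, of the closure of $Y^c\cap U$ in the embedding $\Theta_r$. Cut $Y^{c-1}\cap U$ by $d-c$ general hyperplanes. We obtain a Cohen--Macaulay curve of degree $\delta_{c-1}$ on which the zero scheme of $s_c$ has length $\delta_c$. Applying (\ref{curve}) to its components gives $[r]\delta_c\le e_c\delta_{c-1}$. As $Z$ is projective, $\delta_{n-1}=m_r^{n-1}\deg_\la Y^{n-1}$. Therefore
$$\delta_0\ge\mu\,([r]m_r)^{n-1}.$$
The closure of $\cY$ under $\Theta_r$ is flat over $R$, so its generic fibre has degree at least $\delta_0$. Since $\la^m$ has nonzero sections for all large $m$, it follows that
$$\liminf_{m\to\infty}\ d!\,m^{-d}\rk H^0(\cY,\la^m)\ge\delta_0/m_r^d\ge\mu\,([r]/m_r)^{n-1}.$$
Now let $r\to\infty$.
\end{proof}

\subsection{A Lefschetz theorem}
\begin{theorem}\label{lef}
{\rm (1)} Let $\mathcal W$ be an integral scheme which is proper and surjective over an open neighborhood of $Z$ in $\cY$. Then the preimage of $Z$ in $\mathcal W$ is connected.

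{\rm (2)} Every connected finite Galois \'etale cover of $Z$ extends to $\cY$.
\end{theorem}
\begin{proof}
Let $\cK$ be the function field of $\cY$. We first draw two consequences from Propositions \ref{formal} and \ref{algebraic}.

(a) {\it Every formal section $f\neq0$ of $\la^j$ is rational.} For large $m$, the submodules $fH^0(\cY,\la^{m-j})$ and $H^0(\cY,\la^m)$ of $H^0(\fY,\la^m)$ each have more than half of its rank. So they meet nontrivially.

(b) {\it Every prime divisor $X\subset\cY$ meets $Z$.} Otherwise $X$ is flat over $R$. Choose a section $f$ of some $\la^a$ on $\cY\smallsetminus X$ with a simple pole along $X$. For $1\le j\le m/2a$, take $\gg m^{d-1}$ sections $g$ of $\la^{m-ja}$ on $\cY$ with independent restrictions to $X$. By their pole orders, the products $f^jg$ are independent modulo $H^0(\cY,\la^m)$. They are $\gg m^d$ in number and are regular on $\fY$. This contradicts the two propositions.

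For (1), let $\mathcal A$ be the direct image of $\oo_{\mathcal W}$. It is coherent and torsion-free, so it embeds in a sum of copies of some $\la^a$ of the same rank. If the preimage of $Z$ is disconnected, Stein factorization gives a nontrivial idempotent section of the completion of $\mathcal A$. By (a) this idempotent lies in the field $\mathcal A\otimes\cK$, which is absurd.

For (2), let $Z'\to Z$ have group $J$, and lift it to an \'etale cover $\fY'\to\fY$. The ring $\bigoplus_mH^0(\fY',\la^m)$ is a domain. Let $\cK'$ be its field of fractions of degree zero. By (a), $(\cK')^J=\cK$. If a subgroup $J_0$ acts trivially on $\cK'$, then $\fY'$ and $\fY'/J_0$ have the same sections of $\la^m$ for large $m$. Proposition \ref{formal} then forces $J_0=1$. So $\cK'/\cK$ is Galois with group $J$.

Let $\cY'$ be the normalization of $\cY$ in $\cK'$. For a closed point $y\in Z$, the field $\cK'$ embeds in $\Frac\widehat\oo_{\cY,y}$. Normalization commutes with completion, so $\cY'$ splits completely over $\widehat\oo_{\cY,y}$. Thus $\cY'$ is \'etale along $Z$. Since $\fY'$ is normal, it maps equivariantly to $\cY'$, and this identifies $\cY'|_Z$ with $Z'$.

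The branch locus is closed and misses $Z$. It contains no divisor, by (b). It misses the sections $y_g$, whose closed points lie in $Z$. Away from these sections $\cY$ is regular, so the branch locus is empty by purity.
\end{proof}

\section{Moving covers between places}

\subsection{Transport at one place}
We now prove Proposition \ref{extend}. Put $J=\G_{v_0}/\G'$. By Proposition \ref{basic}, $\G'$ defines a connected $J$-torsor on $Z_{v_0}$. By Theorem \ref{lef}(2) it extends to $Y^\circ_R$, where $R$ is the completed local ring of $C_\ka$ at a point over $v_0$. It descends to $Y^\circ_A$ for a finitely generated subalgebra $A\subset R$ with $\Spec A$ dominating $C_\ka^\circ$.

Choose an integral curve in $\Spec A$ which dominates $C^\circ_\ka$ and passes through the image of the closed point of $\Spec R$. Let $C'$ be its normalization. We obtain a $J$-torsor $\cT$ on $Y^\circ\times_{C^\circ}C'$ and a point $b_{v_0}\in C'(\ka)$ above which $\cT$ restricts to the given torsor on $Z_{v_0}$.

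Let $S'$ be the set of places of $S$ in the image of $C'$; it is cofinite in $S$. For each other $v\in S'$ choose $b_v\in C'(\ka)$ over $v$. Let $R_v$ be the completed local ring at $b_v$. The results of \S\S4--5 apply to each $R_v$. Let $\Omega$ be an algebraic closure of $\ka(C')$, and embed it in an algebraic closure of each $\Frac R_v$.

For $g\in G(\A)/K$, let $T_g$ be the fibre of $\cT$ at the $\Omega$-point $y_g$. Thus $T_{\g g}=T_g$ for $\g\in G(k)$. As $R_v$ is strictly henselian, $T_g$ is also the fibre at $y_g(b_v)$. If $g$ and $g'$ differ only at $v$, they are points of the same copy of $M_v$ in (\ref{unif}). The torsor $\cT$ is trivial on that copy, so we get a bijection
$$\tau^v_{g,g'}:T_g\to T_{g'}.$$
For fixed $v$ these bijections compose, and $\tau^v_{\g g,\g g'}=\tau^v_{g,g'}$.

\subsection{Comparing two places}
\begin{lemma}\label{commute}
Let $v\neq v'$ lie in $S'$, and let $g\in G(\A)$, $h\in G(k_v)$, $h'\in G(k_{v'})$. Then
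$$\tau^{v'}_{gh,\,ghh'}\circ\tau^v_{g,\,gh}=\tau^v_{gh',\,ghh'}\circ\tau^{v'}_{g,\,gh'}.$$
\end{lemma}
\begin{proof}
Over $C^\circ\smallsetminus\{v\}$ consider the Hecke correspondence of $h$. It classifies pairs of shtukas with an isomorphism away from $v$, of relative position $K_vhK_v$. Its projections $p_1,p_2$ to $Y$ are finite \'etale. It has sections $\xi=(y_g,y_{gh})$ and $\xi'=(y_{gh'},y_{ghh'})$.

Modifying both members of $\xi$ at $v'$ maps the connected scheme $M_{v'}$ into the fibre at $b_{v'}$. The image meets $\xi$ and $\xi'$. The correspondence over $R_{v'}$ is normal, so $\xi$ and $\xi'$ lie in one component $\cH$ of its generic fibre. Having a rational point, $\cH$ is geometrically connected and is defined over $\ka(C')$.

We construct an isomorphism $\iota:p_1^*\cT\to p_2^*\cT$ on $\cH_\Omega$ by working over $R_v$. The bounded modifications of $\cE$ at $v$ form a proper scheme over $\cY=Y^\circ_{R_v}$. Let $\overline\cH$ be the normalization of the closure of $\cH$ in it. It is a closed condition that the modified torsor be a point of $Y$, so $p_2$ extends to $\overline\cH$. Modification does not change slopes, so
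$$\overline\cH^{\,b}:=p_1^{-1}(Z_v)=p_2^{-1}(Z_v).$$
As $p_1$ is proper, we may shrink $\cY$ around $Z_v$ so that $p_2$ lands in $Y^\circ$.

On the perfection of $\overline\cH^{\,b}$, the universal isomorphism away from $v$ identifies the two pullbacks of the $\G_v$-torsor $M_v\to Z_v$. By Proposition \ref{basic} it therefore identifies the two pullbacks of $\cT$. This gives a section over $\overline\cH^{\,b}$ of the finite \'etale cover
$$\mathcal I={\rm Isom}(p_1^*\cT,p_2^*\cT)\longrightarrow\overline\cH.$$
By construction, its values at $\xi$ and $\xi'$ are $\tau^v_{g,gh}$ and $\tau^v_{gh',ghh'}$.

By Theorem \ref{lef}(1), $\overline\cH^{\,b}$ is connected, so the section lies in a single component $\mathcal W$ of $\mathcal I$. It is open and closed in the preimage of $Z_v$ in $\mathcal W$, which is connected by the same theorem. Hence $\mathcal W$ has degree one. Components do not change under extension of algebraically closed fields, so $\mathcal W$ gives $\iota$.

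Now work over $R_{v'}$, on the open set where $p_1$ and $p_2$ land in $Y^\circ$. The component of ${\rm Isom}(p_1^*\cT,p_2^*\cT)$ through the section $\iota(\xi)$ has geometrically connected generic fibre. So it has degree one, and $\iota$ extends to the special fibre. Pulled back to $M_{v'}$, it is an isomorphism of trivial torsors on a connected scheme. It therefore commutes with $\tau^{v'}$, as claimed.
\end{proof}

Let $g,g'\in G(\A)/K$ agree outside $S'$. By the lemma, changing one place at a time defines a bijection $\tau_{g,g'}:T_g\to T_{g'}$ independent of all choices. These bijections compose and are invariant under $G(k)$. Hence $\g\mapsto\tau_{\g,1}$ is a homomorphism from $\G_{S'}$ to the permutations of $T_1$. On $\G_{v_0}$ it is the monodromy of the original torsor, whose kernel is $\G'$. This proves Proposition \ref{extend}, and with it Theorem \ref{csp}.

\section{Proofs of Theorems A and B}

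\subsection{Weights}
\begin{proposition}\label{weights}
Let $\G_1$ be a congruence subgroup of $\G_{v_0}$. Every spherical constituent $\rho$ of $L^2(\G_1\backslash\PGL_n(F))$ is tempered or one-dimensional.
\end{proposition}
\begin{proof}
Restrict the functions in $\rho$ to $\SL_n(F)$ and apply strong approximation. We obtain an automorphic representation $\pi$ of $G(\A)$ such that $\pi_{v_0}$ occurs in $\rho|_{\SL_n(F)}$ and is spherical for some hyperspecial subgroup. It is cuspidal because $G$ is anisotropic.

Fix $\overline{\mathbb Q}_\ell\cong\mathbb C$ with $\ell\ne p$. V.~Lafforgue \cite[Th\'eor\`eme 12.3]{VL} attaches to $\pi$ a parameter, which restricts to a homomorphism $\bar\eta:{\rm Gal}_{k'}\to\PGL_n(\overline{\mathbb Q}_\ell)$. It is unramified at $v_0$, where Frobenius acts by the image of the Satake parameter of $\rho$. By \cite[Theorems A and D]{LH} and \cite[Theorem I.9.6]{FS}, its semisimplification at $w$ is the image of the semisimple parameter of a discrete series representation of $\GL_n(k_w)$. By Tate's lifting theorem, $\bar\eta$ lifts to an $n$-dimensional representation $\eta$, which we twist to have determinant of finite order.

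Let $\eta_i$ be the irreducible constituents of $\eta$, of dimensions $n_i$. Each is pure of some weight $\omega_i$ \cite[Th\'eor\`eme VII.6]{LL}. So the weights of the Satake parameter of $\rho$ are the $\omega_i$, with multiplicities $n_i$. If $\eta$ is irreducible they vanish, and $\rho$ is tempered. Assume that $\eta$ is reducible.

Call $\{1-j,3-j,\dots,j-1\}$ a string of length $j$. The discrete series at $w$ is not supercuspidal, as $\eta$ is reducible. Since $n$ is prime, it is a twist of the Steinberg representation. So the weights of $\eta$ at $w$ form one string of length $n$. By \cite[1.8.4]{De}, the weights of $\eta_i$ at $w$ form a union of strings translated by $\omega_i$. Two such strings would overlap or have opposite parities, so there is only one. Thus the $\omega_i$ are integers and, in a suitable order,
\begin{equation}\label{gap}
\omega_{i+1}-\omega_i=n_i+n_{i+1}\ge2.
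\end{equation}

The representation $\rho$ is unitary. By Tadi\'c's classification \cite{Ta}, its weights form a union of strings and of pairs of strings translated by $\pm\alpha$ with $0<\alpha<1$. Integrality excludes the pairs. The longest string runs from the least $\omega_i$ to the greatest in steps of $2$. So every gap in (\ref{gap}) equals $2$, all $n_i$ equal $1$, and this string has length $n$. Hence $\rho$ is one-dimensional.
\end{proof}

\subsection{Conclusion}
Let $n$ be an odd prime. By \S2.1 and Theorem \ref{csp}, $\G$ contains the image of a congruence subgroup $\G_1$. Then $L^2(\G\backslash\PGL_n(F))$ embeds in $L^2(\G_1\backslash\PGL_n(F))$, and $X_\G$ is Ramanujan by Proposition \ref{weights}.

For $n=2$ the group $\G$ is free, and long cyclic covers of $X_\G$ have nontrivial eigenvalues tending to $q+1$. For composite $n$, non-Ramanujan quotients are constructed in \cite{LSV}, using the Jacquet--Langlands correspondence later proved in \cite{BR}. Their finite covers are again non-Ramanujan. This proves Theorem B.

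For $n=3$ we get $P_\G(u)=(1-u^3)(1-q^3u^3)(1-q^6u^3)P(u)$, with all zeros of $P$ on $|u|=q^{-1}$. Gauss's lemma gives $P\in\Z[u]$. Theorem A now follows from Theorem \ref{KL}.

\section{A proof of Theorem C}

\subsection{The lattices}
Write $n=am$ with $a,m\ge2$, and $q=p^f$ with $f\ge2$. There is a prime $r>a+1$ modulo which $q$ has order $a$. Indeed, by Zsigmondy's theorem we can take a primitive prime divisor of $p^{af}-1$, unless $q^a=64$. In that case $q=4$ and we take $r=7$. Choose $c\in(\Z/r)^\times$ outside the subgroup $\langle q\rangle$.

Let $k=\FF_q(t)$ and let $v_0$ be the place $t=1$. Let $D$ have invariants $1/n$ and $-1/n$ at $0$ and $\infty$, and be split elsewhere. Let $\psi$ be a character of order $r$ of the geometric fundamental group of $\mathbb G_m$.

For $x=0,\infty$, an irreducible representation of $D_x^\times$ trivial on $1+\mathfrak p_{D_x}$ has a tame parameter. Its inertial characters correspond, by class field theory, to the characters of $\oo_{D_x}^\times/(1+\mathfrak p_{D_x})=\FF_{q^n}^\times$ which it contains \cite{BH}. Let $\psi_x$ be the character of $\oo_{D_x}^\times$ corresponding to $\psi$. It is trivial on scalars, because $r\nmid q-1$.

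Let $\Sigma$ be a finite set of places other than $0,1,\infty$, one of which has degree prime to $n$. Define a compact open subgroup $K_\Sigma$ of $\PGL_1(D)(\A^{v_0})$ by taking the image of
\begin{itemize}
\item the kernel of $\psi_0\otimes\psi_\infty^c$ on $\oo_{D_0}^\times\times\oo_{D_\infty}^\times$;
\item at $v\in\Sigma$, the stabilizer in $\GL_n(\oo_v)$ of a line modulo $v$;
\item at the other places, $\GL_n(\oo_v)$.
\end{itemize}
Put $\G(\Sigma)=\PGL_1(D)(k)\cap K_\Sigma$. The reduced norms from the groups above give all local units. So strong approximation identifies $L^2(\G(\Sigma)\backslash\PGL_n(F))$ with the $K_\Sigma$-invariants in the automorphic spectrum. As $\Sigma$ grows we get an infinite tower.

The group $\G(\Sigma)$ preserves types, by the product formula. A torsion element therefore fixes a vertex. It lifts to an everywhere integral $\g\in D^\times$, which is algebraic over $\FF_q$ of degree dividing $n$. For $v\in\Sigma$, it has an eigenvalue in the residue field of $v$, so its degree also divides $\deg v$. Hence $\g\in\FF_q$, and $\G(\Sigma)$ is torsion-free.

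\subsection{The spectrum}
We use the global Jacquet--Langlands correspondence \cite{BR}. It matches the automorphic representations of $D^\times$ with the discrete representations of $\GL_n$ whose components at $0$ and $\infty$ transfer to $D_x^\times$, and it preserves semisimple local parameters. By \cite{MW}, a discrete representation is a Speh representation ${\rm Sp}(\tau,m')$, with $\tau$ cuspidal on $\GL_{n/m'}$. By \cite{LL}, $\tau$ is tempered and corresponds to an irreducible Galois representation $\eta$.

First, $X_{\G(\Sigma)}$ is Ramanujan. Suppose that ${\rm Sp}(\tau,m')$ with $m'\ge2$ contributes a spherical constituent. At $v\in\Sigma$, the fixed vector forces the local parameter to be unipotent on inertia, with monodromy of rank at most one. This rank is $m'$ times that of $\eta$, so $\eta$ is unramified at $v$. Thus $\eta$ is lisse on $\mathbb G_m$ and tame at $0$ and $\infty$. Geometrically it is a sum of Kummer characters.

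By the condition at $0$ and $\infty$, there is $j\in\Z/r$ such that these characters are the $\psi^{jq^i}$, and are also the $\psi^{cjq^i}$. As $c\notin\langle q\rangle$, we get $j=0$. So $\eta$ is geometrically trivial, hence of dimension one, and the constituent is one-dimensional.

Second, $X_{\G(\Sigma)}$ is not strongly Ramanujan. Let $D'$ have degree $a$ and invariants $\pm1/a$ at $0,\infty$. Let $K'\subset\PGL_1(D')(\A)$ come from the stabilizer of a line modulo $v_0$, and from the units of a maximal order elsewhere. Since $\deg v_0=1$, the argument of \S8.1 shows that $K'$ meets $\PGL_1(D')(k)$ trivially. Hence there is a nonzero automorphic form which transforms under $K'$ by $\psi_0\otimes\psi_\infty^c$, where these characters are now defined for $D'$.

Let $\tau$ be the transfer to $\GL_a$ of an automorphic representation containing such a form. As $q$ has order $a$ modulo $r$, the components $\tau_0$ and $\tau_\infty$ are supercuspidal. So $\tau$ is cuspidal. It is Iwahori-spherical at $v_0$ and unramified outside $0,1,\infty$.

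For $x=0,\infty$, the representation ${\rm Sp}(\tau_x,m)$ transfers to $D_x^\times$, with the same image as the generalized Steinberg representation built from $\tau_x$. The two images contain $\psi_0$ and $\psi_\infty^c$. So ${\rm Sp}(\tau,m)$ comes from a representation of $\PGL_1(D)(\A)$ with a $K_\Sigma$-fixed vector. Its component at $v_0$ is Iwahori-spherical. It is not tempered because $m\ge2$, and not one-dimensional because $a\ge2$. This proves Theorem C.

\end{document}
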